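# Nearly Optimal Lower Bounds for the Bit Pigeonhole Principle in Cutting Planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cutting planes complexity of the bit pigeonhole principle up to a polylogarithmic factor in the exponent. Every DAG-like cutting planes refutation of $\mathrm{BPHP}_n^m$, with $n$ holes and $n<m=O(n)$ pigeons, has length $2^{n/\mathrm{polylog}(n)}$. This holds with arbitrary coefficients and semantic inferences, and nearly matches the upper bound $2^{O(n)}$ for tree-like resolution. The best previous exponent for DAG-like refutations was roughly $n^{1/3}$. For any polynomial number of pigeons, we prove the lower bound $2^{n^{1/2-o(1)}}$.

Both bounds follow from a lower bound for DAG-like communication protocols that find a collision when each pigeon is confined to a small grid of holes. To get past the exponent $\sqrt n$, we divide the bits of each pigeon between the two players independently at random.

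## 1 Introduction

The cutting planes proof system [CCT87] refutes a CNF formula by reasoning with linear inequalities over Boolean variables. It simulates resolution, and its ability to count gives it polynomial-size refutations of the pigeonhole principle in the unary encoding. The first exponential lower bounds for unrestricted cutting planes were proved by Pudlák [Pud97] and by Haken and Cook [HC99].

The situation changes when holes are named in binary. For $n=2^\ell$ and $m>n$, the bit pigeonhole principle $\mathrm{BPHP}_n^m$ has $\ell$ variables for each of $m$ pigeons. For each pair of pigeons and each $z\in\{0,1\}^\ell$, one clause forbids both pigeons from taking the value $z$. This formula has tree-like resolution refutations of size $2^{O(n)}$ [DGGM24]. It has remained open whether cutting planes can do substantially better.

Hrubeš and Pudlák [HP17] proved a cutting planes lower bound of $2^{\Omega(n^{1/8})}$. Beame and Whitmeyer [BW25] improved it to $2^{\Omega(n^{1/4})}$, and de Rezende and Vinyals [dRV25] reached an exponent of roughly $n^{1/3}$. More is known for tree-like refutations. There, the communication lower bound of Itsykson and Riazanov [IR21] gives an exponent of roughly $\sqrt n$, which [BW25] raised to $n^{1-o(1)}$ using multiparty communication.

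**Our contributions.** We show that the upper bound is nearly optimal for DAG-like refutations. Our bounds count lines and hold for *semantic* cutting planes, where any inequality implied over $\{0,1\}$ by two earlier lines may be inferred.

**Theorem 1.1.** *There is a constant $C$ such that, for all sufficiently large $n$ and all $m>n$, every semantic cutting planes refutation of $\mathrm{BPHP}_n^m$ of length $S$ satisfies*
$$\log S\ \ge\ \frac{n}{(m/n)^6\log^C n}.$$

Thus the shortest refutation has length $2^{\widetilde\Theta(n)}$ whenever $m\le n\cdot\mathrm{polylog}(n)$. This includes the standard principle $m=n+1$ and the weak principle $m=2n$. For larger $m$ we prove the following.

**Theorem 1.2.** *Fix $\gamma>1$ and $\epsilon\in(0,1/2)$. For all sufficiently large $n$ and all $n<m\le n^\gamma$, every semantic cutting planes refutation of $\mathrm{BPHP}_n^m$ has length at least $2^{n^{1/2-\epsilon}}$.*

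Both theorems come from one communication lower bound. A *grid system* consists of maps $\phi_1,\dots,\phi_m$ from $[q]\times[q]$ to a set of holes. In its collision problem, Alice receives $x\in[q]^m$ and Bob receives $y\in[q]^m$. They must find $i\ne j$ with $\phi_i(x_i,y_i)=\phi_j(x_j,y_j)$.

We call $(i,a,b)$ a *cell* of pigeon $i$, with row $a$, column $b$ and hole $\phi_i(a,b)$. For $I\subseteq[m]$, the set of cells *shared in $I$* is
$$\mathrm{Sh}(I)=\{(i,a,b): i\in I,\ \phi_i(a,b)\in\operatorname{im}\phi_j\text{ for some }j\in I\setminus\{i\}\}.$$
The system is *$(W,c)$-sparse* if $|\mathrm{Sh}(I)|\le c|I|$ whenever $|I|\le W$.

**Theorem 1.3.** *For every integer $c\ge1$ there is a constant $C'$ such that the following holds for all sufficiently large $m$. If $q\ge\log^{C'}m$, then every triangle DAG for the collision problem of a $(W,c)$-sparse grid system has size at least $2^{\lfloor W/80\rfloor}$.*

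Triangle DAGs, defined in Section 3, are the communication counterpart of cutting planes refutations.

*Remark 1.4.* When $m>n^2$, no partition of the variables between two players can improve the exponent $1/2$ in Theorem 1.2. There are only $n$ ways to split the bits of a pigeon, so some $n+1$ pigeons are split identically. Suppose Alice holds $k\ge\ell/2$ bits of each. She can name $2^{\ell-k}+1\le\sqrt n+1$ of them that agree on her bits, and Bob then finds a collision among them. This costs $O(\sqrt n\log m)$ bits.

**The bit pigeonhole principle in other systems.** Dantchev, Galesi, Ghani and Martin [DGGM24] proved a resolution lower bound of $2^{\Omega(n/\log n)}$ for all $m$. Braun [Bra26] recently proved an exponential lower bound for unrestricted resolution over parities. Theorem 1.1 shows that, with a linear number of pigeons, cutting planes gains at most a polylogarithmic factor in the exponent over tree-like resolution.

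**Organization.** Section 2 outlines the argument and its relation to earlier techniques, and Section 3 sets up the tools. Section 4 proves the main combinatorial lemma. Section 5 proves Theorem 1.3, and Section 6 derives Theorems 1.1 and 1.2. Section 7 lists the remaining questions.

## 2 Proof overview

### 2.1 Random splits

If all pigeons are split in the same way, the protocol of Remark 1.4 works already for $m=n+1$. We therefore give each pigeon its own random split. We then restrict each player to $q=\mathrm{polylog}(n)$ random values on that pigeon.

Two cells in a common row or column now give a $1/2$-correlated pair of holes. By hypercontractivity, both fall in a fixed set of density $\delta$ with probability at most $\delta^{4/3}$. Since $4/3>1$, a union bound shows that the grid system is sparse up to $W=n/\mathrm{polylog}(n)$ when $m=O(n)$.

### 2.2 From DAGs to short protocols

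Call a set of inputs *small* if it has a cheap cover by partial assignments. Call it *free* if it cannot be made small by deleting a negligible part. Working upward from the sinks of the DAG, we construct for each node a protocol of fixed cost $B$ that finds a collision on the inputs at that node.

As long as one player's set is not free, that player names a partial assignment from the cover. The pigeons named so far are kept in a set $I$. For each cell shared in $I$, both players say whether their value matches it. By sparsity, this takes $O(1)$ bits per pigeon on average, and it determines whether $I$ contains a collision.

Naming a value from a cover costs only $\log L$ bits, where $L\le q^{1/8}$, while the value has probability $1/q$. Hence the inputs on which this process runs for long lie in a few rows and columns, which we delete. The argument needs the second player's reply to be short: sending full values would cost as much as the announcement gains.

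The construction can get stuck only at a rectangle with two free sides and no collision inside $I$. We show that no protocol of cost $B$ finds a collision on such a rectangle. The children of the node already have protocols of cost $B$, so the construction never gets stuck.

### 2.3 Avoiding collisions

To defeat a protocol, we must let Alice name new pigeons without creating a collision. The difficulty is that the pigeons she names depend on her input.

Bob gives up a random half of his values at every pigeon outside $I$. We prove that Alice has an input for which each potential collision involving her named pigeons needs a value that Bob gave up. For a fixed set of pigeons, this follows from the Park–Pham theorem. A planting argument reduces the general case to $O(\log m)$ applications of the fixed case.

### 2.4 Comparison with prior work

The passage from refutations to DAG-like protocols is standard [Sok17, GGKS20]. Random partitions of the variables were used for random CNF formulas in [HP17, FPPR17]. Deleting a few rows and columns at each node comes from bottleneck counting [HC99, Sok24, BW25] and DAG-like lifting [GGKS20]. Sunflower bounds were used for lifting in [LMMPZ22, dRV25], and our closed sets are a variant of closure in expander graphs [AR03].

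The repeated halving in Section 4 follows the pattern of [ALWZ21, FKNP21, PP24]. Its change of measure is a form of the planting argument in [MNSZ22]. Our additions are the per-pigeon random embedding, the short replies in the compression protocol, and the blocking lemma for an input-dependent set of pigeons.

## 3 Preliminaries

Logarithms are in base 2. We write $\mu$ for the uniform measure on $[q]^m$. A *literal* is a pair $(i,a)\in[m]\times[q]$. A *partial assignment* is a set of literals with distinct pigeons, and inputs are viewed as partial assignments of size $m$. A *$p$-random set* contains each element of its ground set independently with probability $p$.

### 3.1 Cutting planes and triangle DAGs

A semantic cutting planes refutation is a sequence of linear inequalities ending in $0\ge1$. Each line encodes a clause, or is implied over $\{0,1\}$ by at most two earlier lines.

A *triangle* is a set of the form $\{(x,y):f_A(x)+f_B(y)>0\}$, for real functions $f_A,f_B$. A *triangle DAG* for a collision problem is a rooted DAG of outdegree at most two, with a triangle $T_v$ at each node $v$, such that:

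- the triangle at the root contains all inputs;
- the triangle at an internal node is contained in the union of the triangles at its children;
- each sink is labeled by a pair of pigeons that collide on every input in its triangle.

Its size is its number of nodes.

### 3.2 Small sets and free sets

A *cover* of a family $\mathcal F$ of sets is a family $\mathcal G$ such that every member of $\mathcal F$ contains a member of $\mathcal G$. We call $\mathcal F$ *$L$-small* if it has a cover with
$$\sum_{g\in\mathcal G}L^{-|g|}\le\tfrac12 .$$
All members of such a cover are nonempty.

**Theorem 3.1** (Park and Pham [PP24]). *There is a constant $\kappa\ge8$ with the following property. Let $\mathcal F$ be a family of subsets of a finite set, each of size at most $m$, where $m\ge2$. If $\mathcal F$ is not $L$-small and $p\ge\kappa\log m/L$, then a $p$-random set contains a member of $\mathcal F$ with probability at least $1/2$.*

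Let $\rho=\lceil\log m\rceil+1$, and let $\Lambda$ be the least power of two that is at least $\kappa\rho^2$. Taking the union of $\rho$ independent samples gives the form we use.

**Corollary 3.2.** *Let $\mathcal F$ be as in Theorem 3.1 and not $L$-small. If elements are selected independently, each with probability at least $\Lambda/L$, then the selected set contains a member of $\mathcal F$ with probability at least $1-1/m$.*

A family of partial assignments is *$L$-small outside $I$* if it has a cover as above using no literal of a pigeon in $I$. This property is preserved when $L$ increases, when $I$ shrinks, and when the family shrinks.

A set $X\subseteq[q]^m$ is *$(L,\tau)$-free outside $I$* if there is no $E$ with $\mu(E)\le\tau$ for which $X\setminus E$ is $L$-small outside $I$. For a general family of partial assignments, $(L,0)$-free means not $L$-small.

**Observation 3.3.** *The following hold for freeness outside a fixed set $I$.*

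1. *An $(L,\tau)$-free set has measure greater than $\tau$, and its supersets are $(L,\tau)$-free.*
2. *If $X_0\cup X_1$ is $(2L,2\tau)$-free, then $X_0$ or $X_1$ is $(L,\tau)$-free.*

The first item is immediate. The second holds because the union of two $L$-small families is $2L$-small.

### 3.3 Closed sets

From here through Section 5, fix a $(W,c)$-sparse grid system with $W\ge80$. Theorem 1.3 is trivial for smaller $W$. Take $m$ large enough that $16^c\le\Lambda\le m$.

Define the monotone function
$$s(I)=\min\{|\mathrm{Sh}(I)|,\ c|I|\}.$$
It equals $|\mathrm{Sh}(I)|$ when $|I|\le W$. A set $I$ is *$d$-closed* if $s(I')-s(I)\le d|I'\setminus I|$ for every $I'\supseteq I$. The empty set is $d$-closed for all $d\ge c$.

Let $\mathrm{cl}_d(A)$ be a fixed superset $I'$ of $A$ maximizing $s(I')-d|I'|$. It is $d$-closed. If $I'=\mathrm{cl}_d(I\cup A)$, then comparison with $I\cup A$ gives
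$$s(I')-d|I'|\ \ge\ s(I)-d|I|-d|A|.\tag{1}$$

A partial assignment of Alice *activates* the cell $(i,a,b)$ if it contains $(i,a)$. One of Bob activates the cell if it contains the *column literal* $(i,b)$.

**Lemma 3.4.** *Let $I$ be $d$-closed and $L\ge1$. Let $\mathcal F\subseteq[q]^m$ and $\tau\ge0$, or let $\mathcal F$ be any family of Alice's partial assignments and $\tau=0$.*

*There are disjoint parts $\mathcal F_\lambda\subseteq\mathcal F$ covering all of $\mathcal F$ except for measure at most $2\tau$, and covering all of it if $\tau=0$. Each part has a $d$-closed set $I_\lambda\supseteq I$, a partial assignment $\beta_\lambda$ with domain in $I_\lambda\setminus I$, and a weight*
$$\omega_\lambda=L^{-|\beta_\lambda|}\,2^{-(s(I_\lambda)-s(I))}.$$
*They satisfy the following.*

1. *Every member of $\mathcal F_\lambda$ contains $\beta_\lambda$.*
2. *$s(I_\lambda)-s(I)\ge d(|I_\lambda\setminus I|-|\beta_\lambda|)$.*
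3. *If $|I_\lambda|\le W$, all members of $\mathcal F_\lambda$ activate the same cells of $\mathrm{Sh}(I_\lambda)\setminus\mathrm{Sh}(I)$.*
4. *$\mathcal F_\lambda$ is $(L,\omega_\lambda\tau)$-free outside $I_\lambda$.*
5. *$\sum_\lambda\omega_\lambda\le1$.*

*Proof.* We grow a tree of triples $(\mathcal F',I',\beta')$ from the root $(\mathcal F,I,\emptyset)$. Each node has a weight $\omega'$ given by the formula above. If $\mathcal F'$ is $(L,\omega'\tau)$-free outside $I'$, we stop and declare it a part.

Otherwise, discard measure at most $\omega'\tau$ so that the rest is $L$-small outside $I'$. Assign each remaining member to an element $g$ of the cover that it contains. For each $g$, put $I''=\mathrm{cl}_d(I'\cup\operatorname{dom}g)$. If $|I''|\le W$, divide the members assigned to $g$ according to the cells of $\mathrm{Sh}(I'')\setminus\mathrm{Sh}(I')$ that they activate. If $|I''|>W$, keep them in one class. Each nonempty class becomes a child, with set $I''$ and partial assignment $\beta'\cup g$.

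The tree is finite because $I'$ grows at every step. Each $g$ gives at most $2^{s(I'')-s(I')}$ children, so the children of a node have total weight at most $\omega'/2$. This proves item 5. It also shows that all nodes together have weight at most 2, so the discarded measure is at most $2\tau$. Item 2 follows by summing (1) along a path. The other items hold by construction. ∎

For the rest of the proof, set
$$Q=\Lambda^{4c+2},\qquad R=\Lambda^{12c+7},\qquad L_0=2\Lambda R,\qquad L_1=2\Lambda L_0,\qquad L=2L_1 .$$
These are powers of two, each bounded by $(\log m)^{O(c)}$. We choose $C'$ in Theorem 1.3 so that $q\ge L^8$.

## 4 Avoiding collisions on an adaptively chosen set

In this section, $I$ is a fixed $2c$-closed set with $|I|\le W/2$. Random sets of literals are drawn from the literals of pigeons outside $I$.

A *conflict* is one of the following:

- a single cell of a pigeon outside $I$ whose hole lies in $\operatorname{im}\phi_j$ for some $j\in I$;
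- a pair of cells with the same hole, belonging to two distinct pigeons outside $I$.

A partial assignment $\alpha$ of Alice activates a conflict if it activates all its cells. A set $K$ of literals *blocks* a conflict if it contains the column literal of one of its cells. We call $\alpha$ *$K$-safe* if $K$ blocks every conflict that $\alpha$ activates.

Suppose that $\alpha\subseteq x$ is $K$-safe and $y\cap K=\emptyset$. Then every collision of $(x,y)$ inside $I\cup\operatorname{dom}\alpha$ is already inside $I$.

### 4.1 One round of blocking

A *spread weighting* is a nonnegative weighting $\nu$ of partial assignments with domains outside $I$ such that
$$\nu\{\alpha:\alpha\supseteq g\}\le R^{-|g|}\quad\text{for every }g.$$
In particular, its total weight $|\nu|$ is at most 1. It is *$h$-bounded* if every member of its support has size at most $h$.

**Lemma 4.1.** *Let $\nu$ be an $h$-bounded spread weighting, where $1\le h\le W/4$. Let $K_1,K_2$ be independent $(1/\Lambda)$-random sets of literals. There is an $(h/2)$-bounded spread weighting $\nu'$, depending on $K_1,K_2$, such that:*

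1. *$\mathbb E|\nu'|\ge|\nu|-2/\Lambda$;*
2. *for every $K'$, if some member of $\operatorname{supp}\nu'$ is $K'$-safe, then some member of $\operatorname{supp}\nu$ is $(K_1\cup K_2\cup K')$-safe.*

*Proof.* For $\alpha\in\operatorname{supp}\nu$, let $V(\alpha)$ be the set of column literals of all cells in conflicts activated by $\alpha$. These cells lie in $\mathrm{Sh}(I\cup\operatorname{dom}\alpha)\setminus\mathrm{Sh}(I)$. Since $I$ is $2c$-closed, $|V(\alpha)|\le2ch$.

**Planting.** For each set $Z$ of literals, let
$$\mathcal F^Z=\{\alpha\in\operatorname{supp}\nu:V(\alpha)\subseteq Z\}.$$
Fix a partition of $\mathcal F^Z$ from Lemma 3.4, with $d=4c$, $\tau=0$, and $Q$ in place of $L$. Item 2 of that lemma and the $2c$-closedness of $I$ give
$$4c(|I_\lambda\setminus I|-|\beta_\lambda|)\le s(I_\lambda)-s(I)\le2c|I_\lambda\setminus I|.$$
It follows that
$$|I_\lambda\setminus I|\le2|\beta_\lambda|,\qquad \omega_\lambda\ge(16^cQ)^{-|\beta_\lambda|}\ge(\Lambda Q)^{-|\beta_\lambda|}.\tag{2}$$

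Call a part *long* if $|\beta_\lambda|>h/4$. For every $Z$, the long parts have total $\nu$-weight at most
$$\sum_{\lambda\text{ long}}R^{-|\beta_\lambda|}\le\sum_{\lambda\text{ long}}\omega_\lambda\Big(\frac{\Lambda Q}{R}\Big)^{|\beta_\lambda|}\le\Lambda^{-(2c+1)h}.$$

Put $Z(\alpha)=K_1\cup V(\alpha)$, so that $\alpha\in\mathcal F^{Z(\alpha)}$. For every fixed $Z\supseteq V(\alpha)$,
$$\Pr[Z(\alpha)=Z]=\Lambda^{|V(\alpha)|}\Pr[K_1=Z].$$
Summing first over $\alpha$ and then over $Z$ yields
$$\sum_\alpha\nu(\alpha)\Pr\big[\alpha\text{ is in a long part of }\mathcal F^{Z(\alpha)}\big]\le\Lambda^{2ch}\Lambda^{-(2c+1)h}\le\frac1\Lambda.\tag{3}$$

**Blocking on a fixed set.** Fix $\alpha$ and $K_1$ such that the part $\mathcal F_\lambda$ of $\mathcal F^{Z(\alpha)}$ containing $\alpha$ is not long. Let $D=\operatorname{dom}\alpha\setminus I_\lambda$. By (2), $|I_\lambda\setminus I|\le h/2$, so $|I_\lambda\cup D|\le W$.

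Since $I_\lambda$ is $4c$-closed, every nonempty $D'\subseteq D$ has a pigeon with at most $4c$ cells in $\mathrm{Sh}(I_\lambda\cup D')$. Starting from $D'=D$, repeatedly pick such a pigeon, call those cells *forbidden*, and remove the pigeon from $D'$. Each pigeon of $D$ receives at most $4c$ forbidden cells, and the following holds.

> $(*)$ A conflict whose pigeons all lie in $I_\lambda\cup D$, with at least one in $D$, contains a forbidden cell.

Indeed, the cell of the first of its pigeons to be removed is forbidden.

For $\alpha'\in\mathcal F_\lambda$, let $P(\alpha')\subseteq D$ be the set of pigeons at which $\alpha'$ activates a forbidden cell. The family $\{P(\alpha'):\alpha'\in\mathcal F_\lambda\}$ is not $(Q/4c)$-small. Otherwise, replace each set $g$ in its cover by the at most $(4c)^{|g|}$ assignments that give each pigeon of $g$ the row of one of its forbidden cells. This would make $\mathcal F_\lambda$ $Q$-small outside $I_\lambda$, contrary to Lemma 3.4.

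Call a pigeon of $D$ *protected* if $K_2$ contains the column literals of all its forbidden cells. These events are independent, and each has probability at least $\Lambda^{-4c}\ge\Lambda/(Q/4c)$. By Corollary 3.2, with probability at least $1-1/m$ there is an $\alpha'\in\mathcal F_\lambda$ for which every pigeon of $P(\alpha')$ is protected. In that case we say that $\alpha$ *succeeds*, with *witness* $\alpha'$ and *fragment* $\alpha|_{I_\lambda}$.

**The new weighting.** Obtain $\nu'$ by moving the weight of each successful $\alpha$ to its fragment and dropping all other weight. A fragment is a subset of $\alpha$ of size at most $h/2$. So $\nu'$ is spread and $(h/2)$-bounded. Item 1 follows from (3) and $1/m\le1/\Lambda$.

For item 2, suppose that the fragment of $\alpha$ is $K'$-safe, and let $\alpha'$ be its witness. Consider a conflict activated by $\alpha'$ and not blocked by $K_1$. Its column literals lie in $V(\alpha')\setminus K_1\subseteq V(\alpha)$, so its pigeons lie in $\operatorname{dom}\alpha$. There are two cases.

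- Some pigeon of the conflict is in $D$. By $(*)$, the conflict contains a forbidden cell. This cell is activated by $\alpha'$, so its pigeon is protected and $K_2$ blocks the conflict.
- All its pigeons are in $I_\lambda\setminus I$. Then its cells lie in $\mathrm{Sh}(I_\lambda)\setminus\mathrm{Sh}(I)$. By item 3 of Lemma 3.4, the fragment of $\alpha$ activates them too, so $K'$ blocks the conflict.

Thus $\alpha'$ is $(K_1\cup K_2\cup K')$-safe. ∎

### 4.2 The blocking lemma

For $Y\subseteq[q]^m$ and a set $K$ of literals, write $Y[K]=\{y\in Y:y\cap K=\emptyset\}$.

**Lemma 4.2.** *Suppose that $X\subseteq[q]^m$ is not $L_0$-small outside $I$, and $Y\subseteq[q]^m$ is not $L_1$-small outside $I$. For each $x\in X$, let $J(x)\subseteq[m]\setminus I$ have size at most $W/4$. Then there are $x\in X$ and $K$ such that $x|_{J(x)}$ is $K$-safe and $Y[K]$ is not $L_0$-small outside $I$.*

*Proof.* We show that a $(1/2)$-random $K$ works with positive probability.

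The family $\mathcal F=\{x|_{J(x)}:x\in X\}$ is not $L_0$-small, since its covers also cover $X$. By Corollary 3.2, a $(1/2R)$-random set contains a member of $\mathcal F$ with probability at least $1/2$. Condition on this event and choose such a member. The chosen member contains a given nonempty $g$ with probability at most $2(2R)^{-|g|}\le R^{-|g|}$. Its distribution is therefore a spread weighting of total weight 1.

Apply Lemma 4.1 repeatedly with fresh random sets, starting from $h=\min\{m,W/4\}$ and stopping when $h<1$. This takes at most $\rho$ rounds. The final weighting is supported on the empty assignment, which is $\emptyset$-safe.

The final total weight is at most 1 and has expectation at least $1-2\rho/\Lambda\ge3/4$. So it is positive with probability at least $3/4$. In that case, item 2 of Lemma 4.1 shows that some member of $\mathcal F$ is safe for the union of all the random sets used. This union is a $p$-random set with $p\le2\rho/\Lambda\le1/2$, and enlarging $K$ preserves safety. Hence $\mathcal F$ has a $K$-safe member with probability at least $3/4$.

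For Bob, let $H$ be a $(1/L_0)$-random set independent of $K$. Then $H\setminus K$ is $(\Lambda/L_1)$-random. By Corollary 3.2, with probability at least $1-1/m$, the set $H$ contains $y|_{[m]\setminus I}$ for some $y\in Y[K]$. If $Y[K]$ is $L_0$-small outside $I$, a union bound over its cover shows that this event has conditional probability at most $1/2$. Hence $Y[K]$ is $L_0$-small outside $I$ with probability at most $2/m$.

The two failure probabilities sum to at most $1/4+2/m<1$. ∎

Sparsity is symmetric in rows and columns, so Lemmas 3.4 and 4.2 also hold with the players exchanged.

## 5 Size lower bound for collision-finding

Set
$$w=\lfloor W/80\rfloor,\qquad B=4w\log L,\qquad\tau_0=L^{-7w}.$$
A *position* is a tuple $(I,X,Y,u)$, with $I\subseteq[m]$ and $X,Y\subseteq[q]^m$, satisfying three conditions.

- **(P1)** $I$ is $2c$-closed and $s(I)\ge2c(|I|-u)$.
- **(P2)** There are $I_A,I_B\subseteq I$ with $|I_A|+|I_B|=u$, such that all members of $X$ agree on $I_A$ and all members of $Y$ agree on $I_B$.
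- **(P3)** No input in $X\times Y$ has a collision inside $I$.

Since $s(I)\le c|I|$, condition (P1) implies
$$|I|\le2u,\qquad s(I)\le2cu.\tag{4}$$
Freeness of a side of a position always means freeness outside its set $I$. Protocols are deterministic, and their output is determined by the transcript.

### 5.1 Communication lower bound from a free position

Define
$$\tau(I,u,t)=\tau_0\,L^{-u}\,2^{-s(I)-t}.$$
The parameter $t$ counts steps of an adversary.

**Lemma 5.1.** *Suppose that (P1) and (P2) hold, $t\le3B+1$, and $\mu(X),\mu(Y)>\tau(I,u,t)$. Then $|I|\le W/4$.*

*Proof.* We have $2^t\le L^{13w}$, and (4) gives $2^{s(I)}\le L^u$. Hence $\tau(I,u,t)\ge L^{-20w-2u}$. By (P2),
$$L^{-40w-4u}<\mu(X)\mu(Y)\le q^{-u}\le L^{-8u}.$$
So $u<10w$, and (4) gives $|I|\le20w\le W/4$. ∎

The next lemma restores the freeness of one side at a controlled cost to the other.

**Lemma 5.2.** *Let $(I,X,Y,u)$ be a position, let $t\le3B$, and put $\tau=\tau(I,u,t)$. Suppose that $X$ is $(L_0,\tau)$-free and $Y$ is $(L_1,\tau)$-free.*

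*Then there is a position $(I',X',Y',u')$ with $X'\subseteq X$ and $Y'\subseteq Y$ in which $X'$ is $(L,\tau')$-free and $Y'$ is $(L_0,\tau')$-free, where $\tau'=\tau(I',u',t+1)$. The same holds with the players exchanged.*

*Proof.* Apply Lemma 3.4 to $X$ with parameters $d=2c$, $L$ and $\tau/2$. For each part $X_\lambda$, put
$$u_\lambda=u+|\beta_\lambda|,\qquad\tau_\lambda=\omega_\lambda\tau/2=\tau(I_\lambda,u_\lambda,t+1).$$
The tuple $(I_\lambda,X_\lambda,Y,u_\lambda)$ satisfies (P1) and (P2), and both its sides have measure greater than $\tau_\lambda$. Lemma 5.1 gives $|I_\lambda|\le W/4$, and likewise $|I|\le W/4$.

Let $Y_\lambda$ consist of those $y\in Y$ that form no collision inside $I_\lambda$ with any $x\in X_\lambda$. Then $(I_\lambda,X_\lambda,Y_\lambda,u_\lambda)$ is a position. It suffices to show that some $Y_\lambda$ is $(L_0,\tau_\lambda)$-free outside $I_\lambda$.

Suppose not. For each $\lambda$, choose $E_\lambda$ of measure at most $\tau_\lambda$ such that $Y_\lambda\setminus E_\lambda$ is $L_0$-small outside $I_\lambda$. Put
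$$X^\circ=\bigcup_\lambda X_\lambda,\qquad Y^\circ=Y\setminus\bigcup_\lambda E_\lambda.$$
Each side has lost measure at most $\tau$. So, outside $I$, the set $X^\circ$ is not $L_0$-small and $Y^\circ$ is not $L_1$-small.

Apply Lemma 4.2 to these sets, with $J(x)=I_\lambda\setminus I$ for $x\in X_\lambda$. We obtain $K$, $\lambda$ and $x\in X_\lambda$ such that $x|_{I_\lambda\setminus I}$ is $K$-safe and $Y^\circ[K]$ is not $L_0$-small outside $I$.

By item 3 of Lemma 3.4, the restrictions to $I_\lambda\setminus I$ of all members of $X_\lambda$ activate the same conflicts. So they are all $K$-safe. Together with (P3), this gives $Y^\circ[K]\subseteq Y_\lambda\setminus E_\lambda$. The latter set is $L_0$-small outside $I_\lambda$, and hence outside $I$, a contradiction. ∎

**Lemma 5.3.** *Let $(I,X,Y,u)$ be a position whose sides are both $(L_1,\tau_0/2)$-free. No protocol of cost at most $B$ finds a collision on every input in $X\times Y$.*

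*Proof.* We descend the protocol tree. After $j$ bits, we maintain a position inside the original rectangle, all of whose inputs reach the current node. For some $t\le3j+1$, one side is $(L_1,\tau)$-free and the other is $(L_0,\tau)$-free, where $\tau=\tau(I,u,t)$ is computed from the current position. This holds initially with $t=1$.

Suppose that Alice speaks next; the other case is symmetric. If Bob's side is not the $L_1$-free one, apply Lemma 5.2 with the players exchanged to make it $L$-free. Then apply Lemma 5.2 to make Alice's side $L$-free and Bob's side $L_0$-free.

Alice's next bit divides her side in two. Since $L=2L_1$, Observation 3.3 shows that one part is $L_1$-free with the threshold halved. We follow that part. The parameter $t$ has increased by at most 3.

We eventually reach a leaf, labeled by a pair $\{i,i'\}$. By Lemma 5.1, the current set $I$ has size at most $W/4$. Apply Lemma 4.2, exchanging the players if necessary, with the constant choice $J=\{i,i'\}\setminus I$. A family that is not small is nonempty, so we obtain an input at this leaf with no collision inside $I\cup\{i,i'\}$. The protocol errs on that input. ∎

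### 5.2 Short protocols for triangles

Given a triangle $\{f_A(x)+f_B(y)>0\}$, order Alice's inputs by decreasing $f_A$ and Bob's by decreasing $f_B$, breaking ties arbitrarily. If $(x,y)$ lies in the triangle, so does every $(x',y')$ with $x'\le x$ and $y'\le y$ in these orders.

**Lemma 5.4.** *Let $T$ be a triangle, and let $X,Y$ be $(L,\tau_0)$-free outside $I$. There are $X'\subseteq X$ and $Y'\subseteq Y$, both $(L_1,\tau_0/2)$-free outside $I$, such that $X'\times Y'$ is contained in $T$ or disjoint from $T$.*

*Proof.* Let $x^*$ be the first element of $X$ for which the initial segment $X_{\le x^*}$ is $(L_1,\tau_0/2)$-free. The segment $X_{<x^*}$ does not have this property, so $X_{\ge x^*}$ does, by Observation 3.3. Define $y^*$ in the same way. If $(x^*,y^*)\in T$, take $X_{\le x^*}\times Y_{\le y^*}$. Otherwise take $X_{\ge x^*}\times Y_{\ge y^*}$. ∎

**Lemma 5.5.** *Let $T$ be a triangle and let $X^*,Y^*\subseteq[q]^m$. Suppose that no position with $X\times Y\subseteq T\cap(X^*\times Y^*)$ has two $(L,\tau_0)$-free sides.*

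*Then one can delete measure at most $L^{-2w}$ from each of $X^*$ and $Y^*$ so that a protocol of cost at most $B$ finds a collision on every remaining input in $T$.*

*Proof.* We define the protocol and the deletions together. A state of the protocol is a tuple $(I,X,Y,u)$ with nonempty sides that satisfies (P1) and (P2), with $|I_A|,|I_B|\le w$. By (4), $|I|\le4w\le W$. We also require that all members of $X$ activate the same cells of $\mathrm{Sh}(I)$, and likewise for $Y$. The initial state is $(\emptyset,X^*,Y^*,0)$; if a side is empty, there is nothing to prove.

A collision inside $I$ corresponds to two cells of $\mathrm{Sh}(I)$, from distinct pigeons and with the same hole, that both players activate. So if one input of the state has such a collision, all its inputs have the same one. The protocol then outputs it.

Otherwise the state is a position. Let $X_0$ be the longest initial segment of $X$ that is not $(L,\tau_0)$-free outside $I$, and define $Y_0$ similarly. These segments may be empty. We claim that
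$$T\cap(X\times Y)\subseteq(X_0\times Y)\cup(X\times Y_0).\tag{5}$$
For an input $(x,y)$ violating (5), the segments $X_{\le x}$ and $Y_{\le y}$ would both be free, and their product would lie in $T$. This is excluded by the hypothesis.

Delete measure at most $\tau_0$ from $X_0$ to make it $L$-small outside $I$. Assign each remaining $x\in X_0$ to a member $g\subseteq x$ of the cover. Also delete those $x$ for which $|I_A|+|g|>w$. These have measure at most
$$\sum_{g:\,|I_A|+|g|>w}q^{-|I_A|-|g|}\le\sum_gL^{-|g|}(L/q)^w\le\tau_0.$$
Treat $Y_0$ in the same way.

The next round has three steps.

1. Alice says whether $x\in X_0$.
2. If so, she announces the member $g$ assigned to $x$. Otherwise $y\in Y_0$ by (5), and Bob announces the member assigned to $y$. By Kraft's inequality, there is a prefix code in which $g$ takes $|g|\log L$ bits.
3. Put $I'=\mathrm{cl}_{2c}(I\cup\operatorname{dom}g)$. Each player says which cells of $\mathrm{Sh}(I')\setminus\mathrm{Sh}(I)$ their input activates.

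The new state has set $I'$ and the sides consistent with these messages. We add $\operatorname{dom}g$ to $I_A$ or $I_B$, according to who announced it. Condition (P1) follows from (1), and the other requirements hold by construction. Each round increases $u$, which never exceeds $2w$. So the protocol ends with a collision on every undeleted input in $T$.

By (4), the number of bits sent before reaching a state is at most
$$u+u\log L+2s(I)\le u(1+4c+\log L)\le2u\log L\le B.$$
On all other inputs, the protocol may be completed arbitrarily within this cost.

Distinct states have distinct partial transcripts, so there are at most $2^{B+1}=2L^{4w}$ states. Each deletes measure at most $2\tau_0$ from each side. The total for each side is at most $4L^{-3w}\le L^{-2w}$. ∎

### 5.3 Putting everything together

*Proof of Theorem 1.3.* Suppose that there is a triangle DAG of size at most $L^{2w}/2$. Start with $X^*=Y^*=[q]^m$, and process the nodes with children before parents. We delete measure at most $L^{-2w}$ from each side per node. We maintain that each processed node $v$ has a protocol of cost at most $B$ that finds a collision on $T_v\cap(X^*\times Y^*)$. Later deletions preserve this property.

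At a sink, the protocol outputs the label. Let $v$ be an internal node with children $v'$ and $v''$, possibly equal. Suppose that $T_v\cap(X^*\times Y^*)$ contains a position with two $(L,\tau_0)$-free sides. By Lemma 5.4, it contains a position with two $(L_1,\tau_0/2)$-free sides that lies inside $T_{v'}$ or is disjoint from $T_{v'}$. In the second case it lies inside $T_{v''}$. Either way, the protocol of a child contradicts Lemma 5.3. So Lemma 5.5 applies and supplies the protocol for $v$.

At the end, $\mu(X^*),\mu(Y^*)\ge1/2$. An $L_1$-small set has measure at most
$$\sum_gq^{-|g|}\le\frac{L_1}{q}\sum_gL_1^{-|g|}<\frac14.$$
Thus both sides of the position $(\emptyset,X^*,Y^*,0)$ are $(L_1,\tau_0/2)$-free. The protocol for the root now contradicts Lemma 5.3.

The size of the DAG therefore exceeds $L^{2w}/2\ge2^w$. ∎

## 6 Lower bounds for the bit pigeonhole principle

### 6.1 From refutations to grid systems

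A *Boolean grid* consists of a split $U\subseteq[\ell]$, row strings $r_1,\dots,r_q\in\{0,1\}^U$, and column strings $r'_1,\dots,r'_q\in\{0,1\}^{[\ell]\setminus U}$. It defines the map
$$\phi(a,b)=(r_a,r'_b)\in\{0,1\}^\ell.$$

**Lemma 6.1.** *A semantic cutting planes refutation of $\mathrm{BPHP}_n^m$ of length $S$ gives a triangle DAG of size at most $S$ for the collision problem of any system of $m$ Boolean grids.*

*Proof.* Substitute $\phi_i(x_i,y_i)$ for the variables of pigeon $i$. Each variable becomes a function of $x$ alone or of $y$ alone. Hence the inputs falsifying a linear inequality form a triangle.

An input falsifying a derived line falsifies one of its premises, and every input falsifies the last line. An input falsifying a clause has a collision on the pair named by that clause. A line derived from no premises has an empty triangle and can receive any label. ∎

We will verify sparsity through the following criterion.

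**Lemma 6.2.** *Suppose that each $\phi_i$ is at most $r$-to-one. Suppose also that every nonempty $I$ with $|I|\le W$ has a pigeon with at most $d$ cells in $\mathrm{Sh}(I)$. Then the system is $(W,(r+1)d)$-sparse.*

*Proof.* Remove such a pigeon $i$ from $I$. This removes at most $d$ of its own cells from $\mathrm{Sh}(I)$. A cell of another pigeon stops being shared only if its hole belonged to that pigeon and $i$ alone. There are at most $d$ such holes, and each accounts for at most $r$ cells. The claim follows by induction on $|I|$. ∎

### 6.2 Independent random splits

We use the small-set expansion theorem [OD14, Section 9.5] with correlation $1/2$. Let $z\in\{0,1\}^\ell$ be uniform, and obtain $z'$ by independently resampling each coordinate with probability $1/2$. For every $\Omega\subseteq\{0,1\}^\ell$ of density $\delta$,
$$\Pr[z\in\Omega\text{ and }z'\in\Omega]\le\delta^{4/3}.\tag{6}$$

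**Lemma 6.3.** *There is an absolute constant $c$ such that the following holds for all sufficiently large $n$. If $n<m\le n^2$ and $q\le n^{1/100}$, there is a $(W,c)$-sparse system of $m$ Boolean grids with*
$$W=\frac{n}{\big(40(m/n)q^6\big)^6}.$$

*Proof.* Choose the grids independently. For each one, sample $U$ and all strings uniformly. Condition on $\ell/3\le|U|\le2\ell/3$, on the row strings being distinct, and on the column strings being distinct. This event has probability $1-o(1)$, so conditioning at most doubles probabilities. Every $\phi_i$ is injective.

**Pairwise intersections.** Fix a set $\Omega$ of at most $q^2$ holes. If a grid has more than 256 cells in $\Omega$, these cells meet at least 16 rows or at least 16 columns.

A row can meet $\Omega$ only if its string is the restriction to $U$ of a point of $\Omega$. For a balanced split, a uniform string has this property with probability at most $q^2n^{-1/3}$. The same holds for columns. So the probability of more than 256 cells in $\Omega$ is at most
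$$4(q^3n^{-1/3})^{16}\le4n^{-4.8}.$$
By a union bound, with probability $1-o(1)$ every two grids have at most 256 holes in common.

**Two cells in a fixed set.** Before conditioning, the holes of two distinct cells in a common row or column are distributed as $(z,z')$ in (6). The holes of two cells in different rows and columns are independent and uniform. Summing over the at most $q^4/2$ pairs and allowing for the conditioning, we get, for any fixed $\Omega$ of density at most $\delta\le1$,
$$\Pr[\text{the grid has at least two cells in }\Omega]\le q^4\delta^{4/3}.\tag{7}$$

Call a set $I$ of $k\ge1$ pigeons *crowded* if it has disjoint subsets $I_0,I_1$ with $|I_1|\ge7k/8$, such that every pigeon of $I_1$ has at least two cells with holes in $\bigcup_{j\in I_0}\operatorname{im}\phi_j$. This union has density at most $kq^2/n$.

Expose the grids of $I_0$ first and apply (7) to those of $I_1$. For $k\le W$, the probability that some $k$-set is crowded is at most
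$$\binom mk3^k\Big(q^4(kq^2/n)^{4/3}\Big)^{7k/8}\le\Big(9\,\frac mn\,q^6\,(k/n)^{1/6}\Big)^k\le4^{-k}.$$
These bounds sum to at most $1/3$. We can therefore fix grids with pairwise intersections of size at most 256 and no crowded set of size at most $W$.

**Sparsity.** Let $d=256\cdot200$. Suppose that $1\le|I|\le W$ and every pigeon of $I$ has more than $d$ cells in $\mathrm{Sh}(I)$. For each $i\in I$, we can greedily select 200 of these cells and assign them to 200 distinct partners in $I\setminus\{i\}$ whose grids contain the respective holes.

Let $I_0$ be a $(1/10)$-random subset of $I$. The probability that $i\notin I_0$ and at least two of its partners lie in $I_0$ is
$$0.9\big(1-0.9^{200}-20\cdot0.9^{199}\big)>7/8.$$
By averaging, $I$ is crowded, a contradiction. Lemma 6.2 now gives sparsity with $c=2d$. ∎

*Proof of Theorem 1.1.* Let $E=n/((m/n)^6\log^Cn)$. If $E\le1$, the claim holds because every refutation has at least two lines. Otherwise $m\le n^2$.

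Take $c$ from Lemma 6.3, take the corresponding $C'$ from Theorem 1.3, and set $q=\lceil\log^{C'}m\rceil$. For large $n$ we have $q\le n^{1/100}$. If $C$ is sufficiently large, Lemma 6.3 gives a $(W,c)$-sparse system with $W\ge160E$. By Lemma 6.1 and Theorem 1.3,
$$\log S\ge\lfloor W/80\rfloor\ge E.\qquad∎$$

### 6.3 Polynomially many pigeons

**Lemma 6.4.** *Fix $\gamma>1$ and $\epsilon\in(0,1/2)$. There is a constant $c$ such that the following holds for all sufficiently large $n$. If $m\le n^\gamma$ and $q\le n^{\epsilon/5}$, there is an $(n^{1/2-\epsilon},c)$-sparse system of $m$ Boolean grids.*

*Proof.* Use the split $U=\{1,\dots,\lfloor\ell/2\rfloor\}$ for every pigeon, and choose all row and column strings independently and uniformly. Each string has at least $N=\sqrt{n/2}$ possible values. Put $W=n^{1/2-\epsilon}$ and $t=\lceil4\gamma/\epsilon\rceil$.

For a set $I$ of $k$ pigeons, with $1\le k\le W$, expose its $2qk$ strings in order. Call a row string a *repeat* if it equals an earlier row string, and likewise for columns. Given the past, each string is a repeat with probability at most $qk/N$. So the probability of at least $tk$ repeats is at most
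$$\binom{2qk}{tk}\Big(\frac{qk}N\Big)^{tk}\le\Big(\frac{2eq^2W}{N}\Big)^{tk}\le n^{-\epsilon tk/2}\le n^{-2\gamma k}.$$
There are at most $n^{\gamma k}$ sets of size $k$. By a union bound, we can fix the strings so that every nonempty $I$ with $|I|\le W$ has fewer than $t|I|$ repeats.

Taking $|I|=1$ shows that each $\phi_i$ is at most $t^2$-to-one. For general $I$, fewer than $2t|I|$ of its strings equal another of its strings of the same kind. Some pigeon therefore has fewer than $2t$ such strings. A shared cell needs both its row string and its column string to be among them, so this pigeon has at most $t^2$ cells in $\mathrm{Sh}(I)$. Lemma 6.2 gives $c=(t^2+1)t^2$. ∎

*Proof of Theorem 1.2.* Take $c$ from Lemma 6.4, applied with $\epsilon/2$ in place of $\epsilon$. Take the corresponding $C'$ from Theorem 1.3, and set $q=\lceil\log^{C'}m\rceil$. For large $n$ we have $q\le n^{\epsilon/10}$. Lemma 6.1 and Theorem 1.3 then give
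$$\log S\ge\lfloor n^{1/2-\epsilon/2}/80\rfloor\ge n^{1/2-\epsilon}.\qquad∎$$

## 7 Concluding remarks

We do not know whether the cutting planes length of $\mathrm{BPHP}_n^{n+1}$ is $2^{\Theta(n)}$. Our polylogarithmic loss comes from the size of the grids, which must absorb the logarithmic factors in Theorem 3.1 and in the iteration of Lemma 4.1. A version of Theorem 1.3 for constant $q$, combined with Lemma 6.3, would remove it.

The very weak principle also remains open. For superpolynomial $m$, our theorems do not improve the earlier bounds. Already for $m>n^2$, Remark 1.4 shows that an exponent substantially above $\sqrt n$ requires more than a partition of the variables between two players.
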